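# Reversible entanglement is pure entanglement with local labels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a structure theorem for finite-dimensional bipartite states whose distillable entanglement equals their entanglement cost. Every such state is a mixture of pure states, any two of which are either locally orthogonal or identical up to local ancillas. It follows that every entangled state of full rank is irreversible, as is almost every entangled state of each rank at least two. This proves the conjecture that irreversibility is generic. We classify the reversible states completely when one party holds a qubit or a qutrit, and in all dimensions when the rank is two. The results remain valid when distillation may use PPT operations.

## 1. The problem and earlier work

Rudolph's cross-norm measures [1] show that the basic axioms do not single out one measure of entanglement. Under additional asymptotic axioms, every measure lies between the distillable entanglement $E_D$ and the entanglement cost $E_C$ [2]. The amount of entanglement in a state is therefore unambiguous when $E_D=E_C$. Such states are called *reversible*.

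Pure states are reversible [3], as are mixtures of pure states carrying locally readable tags [4, 5]. It has long been expected that reversibility occurs only for reasons of this kind. Vollbrecht, Werner and Wolf [5] verified this for a symmetric family, as evidence for the conjecture that irreversibility is generic among mixed states.

The main earlier results are the following.

- Irreversibility is known for particular states and families [5–7]. Some examples remain irreversible under larger classes of operations [8].
- Every entangled state has $E_C>0$, so every bound entangled state is irreversible [9].
- Random states in high dimension, in suitable ranges of rank, are irreversible unless their entanglement of formation $E_F$ is very strongly nonadditive [10].
- Recently, $E_C=E_F$ was proved for two qubits [11], and new upper bounds on distillation were found [12].

To my knowledge, no structure theorem for general reversible states was known, and the genericity conjecture was open. The obstacle is the formula [13]
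$$E_C(\rho)=\lim_n \tfrac1n E_F(\rho^{\otimes n})=\inf_n \tfrac1n E_F(\rho^{\otimes n}),$$
in which the regularization cannot in general be removed [14]. Our key step shows that reversibility forces it to be removable.

## 2. Results

All spaces are finite-dimensional and logarithms are natural. Put $d=d_Ad_B$. We use $\psi$ for both a unit vector and its projector, and $E(\psi)$ for its entropy of entanglement. A pure-state ensemble $\rho=\sum_zp_z\psi_z$ is finite and has all $p_z>0$. It is *optimal* if $\sum_zp_zE(\psi_z)=E_F(\rho)$.

Let $\Gamma$ be the partial transpose on $B$. Let $E_D^{\rm PPT}$ be the distillation rate under channels $\Lambda$ for which $\Gamma\Lambda\Gamma$ is completely positive. Then
$$E_D\le E_D^{\rm PPT}\le E_C\le E_F .$$

Two pure states $\psi,\psi'$ are called

- **locally orthogonal** if their marginals on $A$, or their marginals on $B$, have orthogonal supports;
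- **parallel** if, up to one common pair of local isometries,
$$\psi=\varphi\otimes x\otimes y,\qquad \psi'=\varphi\otimes x'\otimes y'.$$
Here $\varphi$ is a bipartite pure state, $x,x'$ are ancilla vectors held by Alice, and $y,y'$ are ancilla vectors held by Bob.

**Theorem 1 (structure).** Suppose $E_D^{\rm PPT}(\rho)=E_C(\rho)$, as holds for every reversible state. Then $E_C(\rho)=E_F(\rho)$. In every optimal ensemble for $\rho$, any two members are locally orthogonal or parallel.

**Theorem 2 (irreversibility is generic).**

(a) Every entangled state of rank at least $d-2$ satisfies $E_D^{\rm PPT}<E_C$. Its squashed entanglement $E_{sq}$ is also strictly smaller than $E_C$.

(b) Let $2\le r\le d$. For Haar-almost every $r$-dimensional subspace $S\subseteq A\otimes B$, every entangled state with support $S$ satisfies $E_D^{\rm PPT}<E_C$.

Part (a) covers every entangled state that contains any amount of white noise.

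**Theorem 3 (classification).** In the following two cases, each of the conditions $E_D(\rho)=E_C(\rho)$ and $E_D^{\rm PPT}(\rho)=E_C(\rho)$ is equivalent to the stated form.

(a) For $d_A\le3$ and arbitrary $d_B$:
$$\rho=p_0\sigma_0+\sum_{c\ge1}p_c\,\varphi_c\otimes\sigma_c .$$
Here $(p_c)_{c\ge 0}$ is a probability vector, and $B$ contains mutually orthogonal subspaces $B_c\otimes B_c'$ with projectors $Q_c$. Each $\varphi_c$ is an entangled pure state on $AB_c$, with support projector $P_c$ on $A$. Each $\sigma_c$, $c\ge1$, is a state on $B'_c$. The state $\sigma_0$ is separable, and $(P_c\otimes Q_c)\sigma_0=0$ for all $c\ge 1$.

(b) For rank two and arbitrary dimensions: $\rho$ is a mixture of two locally orthogonal pure states, or, up to local isometries, $\rho=\varphi\otimes\sigma$ with $\varphi$ pure and $\sigma$ separable.

I do not obtain a necessary and sufficient condition in all cases. Section 7 explains what remains.

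The key step concerns the regularized c-squashed entanglement [15],
$$J(\rho)=\inf\frac1{2n}I(A^n:B^n|W).$$
The infimum is over $n$ and all finite decompositions $\rho^{\otimes n}=\sum_wq_w\rho_w$ into possibly mixed states, with classical label $W$. Pure-state decompositions give $J\le E_C$. Additivity of squashed entanglement [16] gives $E_{sq}\le J$.

**Theorem 4 (removing the regularization).** If $J(\rho)=E_C(\rho)$, then $E_C(\rho)=E_F(\rho)$.

## 3. Tools

Besides standard entropy inequalities and typicality, we use five published results.

- **Rains' bound** [17]. For every $\tau\ge0$ whose support contains that of $\rho$,
$$E_D^{\rm PPT}(\rho)\le D(\rho\|\tau)+\log\|\tau^\Gamma\|_1,$$
where $D(\rho\|\tau)=\operatorname{tr}\rho(\log\rho-\log\tau)$.
- **Uhlmann's theorem.** Let $\theta_{XY}$ be pure and $\xi_{XY'}$ arbitrary. Some channel $Y\to Y'$ maps $\theta$ to a state whose fidelity with $\xi$ is at least $F(\theta_X,\xi_X)$, where $F(\alpha,\beta)=\|\sqrt\alpha\sqrt\beta\|_1$.
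- **Recovery** [18]. For every state $\omega_{ABC}$ there is a channel $\mathcal R:B\to BC$ with $-2\log F(\omega,\mathcal R(\omega_{AB}))\le I(A:C|B)$.
- **Markov structure** [19]. If $I(A:C|B)_\omega=0$, then $B=\bigoplus_jL_j\otimes R_j$ and $\omega=\bigoplus_jq_j\,\sigma_j^{AL_j}\otimes\xi_j^{R_jC}$.
- **Continuity** [20]. $E_F$ is continuous. The conditional entropy $S(X|Y)$ has a modulus of continuity in trace norm that depends only on $\dim X$ (Alicki–Fannes).

**Lemma 5.** $E_D^{\rm PPT}\le J$.

*Proof.* Since $E_D^{\rm PPT}(\rho^{\otimes n})\ge nE_D^{\rm PPT}(\rho)$, it suffices to show $E_D^{\rm PPT}(\omega)\le\frac12I(A:B|W)$ whenever $\omega=\sum_wq_w\omega_w$.

Fix $\delta>0$, draw $w_1,\dots,w_m$ independently from $q$, and put $\Omega=\bigotimes_i\omega_{w_i}$. Let $\Pi,\Pi_A,\Pi_B$ be the conditionally $\delta$-typical projectors of $\Omega$ and its marginals. Set
$$X=(\Pi_A\otimes\Pi_B)\,\Pi\Omega\Pi\,(\Pi_A\otimes\Pi_B).$$
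Then $\mathbb E\|X-\Omega\|_1\to0$ and $\|X\|_2^2\le\|X\|_\infty\le e^{-m(S(AB|W)-\delta)}$. Hence
$$\|X^\Gamma\|_1\le(\operatorname{rk}\Pi_A\operatorname{rk}\Pi_B)^{1/2}\|X\|_2\le e^{m(I(A:B|W)+3\delta)/2}.$$
A maximally entangled state $\Phi_M$ of Schmidt rank $M$ has $\|\Phi_M^\Gamma\|_\infty=1/M$. So every PPT channel satisfies $\operatorname{tr}\Phi_M\Lambda(X)\le\|X^\Gamma\|_1/M$. After averaging over the $w_i$, the distillation fidelity tends to zero at every rate above $(I(A:B|W)+3\delta)/2$. ∎

## 4. Proof of Theorem 4

Assume $J(\rho)=E_C(\rho)=e$. From an optimal ensemble for many copies, we first extract two approximate Markov conditions on one copy. We then show that these conditions bound $E_F$.

**Lemma 6.** For every $\varepsilon>0$ there is an ensemble of pure states on some space $AA'BB'$, with label $W$ and average $AB$-marginal $\rho$, such that
$$I(A:B|W)\le2e+\varepsilon,\qquad I(A:B'|BW)\le\varepsilon,\qquad I(A':B|AW)\le\varepsilon .$$

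*Proof.* We measure a few copies to decorrelate the others, an idea from correlation rounding [21]. Here we must decorrelate a *quantum* block that is much larger than the set of measured copies.

**Setup.** Take an optimal ensemble for $\rho^{\otimes n}$. Apply a uniformly random permutation to the copies, and include the permutation in the label $Z$. All entropic quantities conditioned on $Z$ are then symmetric in the copies. We have
$$S(B^n|Z)=ne+\Delta_n,\qquad 0\le\Delta_n=o(n).$$

Write $C_i=A_iB_i$. Fix informationally complete rank-one POVMs on $A$ and on $B$. Their product has some number $s$ of outcomes. Let $X_i$ be its outcome on $C_i$. By symmetry,
$$f(k)=H(X_{k+1}|ZX_1\dots X_k)$$
is nonincreasing in $k$, and it lies in $[0,\log s]$.

Fix an integer $N\ge1$ and put $k_t=(3N^2)^t(\lfloor\Delta_n\rfloor+1)$. Take $n$ so large that $k_N<n$. For some $t<N$,
$$f(k_t)-f(k_{t+1})\le(\log s)/N .$$
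Put $k=k_t$, $m=Nk$ and $\ell=N^2k$. Then $\Delta_n\le k$ and $k+m+\ell\le k_{t+1}<n$.

Measure the first $k$ copies. Let $W=ZX_1\dots X_k$ and $U=\{k+1,\dots,n\}$. Given $W$, the state of $C_U$ is pure, and its average is $\rho^{\otimes(n-k)}$. Local measurements do not increase average entanglement, so
$$S(B_U|W)\le ne+\Delta_n. \tag{1}$$

**Decorrelation.** Let $T\subset U$ with $|T|\le m$. Let $Y_1,\dots,Y_\ell$ be the measurement outcomes on $\ell$ copies in $U\setminus T$. We have $I(Y_1\dots Y_\ell:C_T|W)\le m\log d$. By the chain rule, some $j$ satisfies $I(Y_j:C_T|WY_{<j})\le(\log d)/N$. Also,
$$I(Y_j:Y_{<j}|W)=f(k)-f(k+j-1)\le(\log s)/N .$$
The sum of these two quantities bounds $I(Y_j:C_T|W)$. By symmetry,
$$I(X_i:C_T|W)\le\log(sd)/N\qquad\text{for all }i\in U\setminus T .$$

By Pinsker's inequality, the conditional state of $X_iC_T$ is, on average over $W$, within trace distance $O(N^{-1/2})$ of the product of its marginals. The measurement map has a linear left inverse, whose diamond norm depends only on the fixed POVM. So the same estimate holds for $C_iC_T$. The Alicki–Fannes bound, applied to $S(C_i|C_TW)$, now gives
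$$I(C_i:C_T|W)\le\eta_N. \tag{2}$$
Here $\eta_N\to0$ as $N\to\infty$, and $\eta_N$ does not depend on $n$ or $T$.

**Using $J(\rho)=e$.** Take $|T|=m$ and put $T'=U\setminus T$. Conditional purity gives
$$I(A_T:B_U|W)+I(A_{T'}:B_U|W)=2S(B_U|W).$$
By the definition of $J$,
$$I(A_{T'}:B_U|W)\ge I(A_{T'}:B_{T'}|W)\ge2(n-k-m)e .$$
Combining these with (1),
$$I(A_T:B_U|W)\le2me+2ke+2\Delta_n .$$
On the other hand, the chain rule, (2) and symmetry give, for any $i\in U$,
$$I(A_T:B_U|W)=\sum_{j\in T}I(A_j:B_U|A_{T\cap[1,j)}W)\ge m\big(I(A_i:B_U|W)-\eta_N\big).$$
For $N$ large enough, it follows that
$$I(A_i:B_U|W)\le2e+\frac{2(e+1)}N+\eta_N\le2e+\varepsilon .$$
The same argument bounds $I(A_U:B_i|W)$. Finally, $I(A_i:B_i|W)\ge2e$ by the definition of $J$. The chain rule now proves the lemma, with $AB=C_i$ and $A'B'=C_{U\setminus\{i\}}$. ∎

In the next lemma, it is essential that $\delta$ does not depend on the dimensions of $A'$ and $B'$.

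**Lemma 7.** Fix $A$, $B$ and $\varepsilon>0$. There is $\delta>0$ such that every pure state $\Psi$ on any $AA'BB'$ with $I(A:B'|B)\le\delta$ and $I(A':B|A)\le\delta$ satisfies
$$E_F(\Psi_{AB})\le\tfrac12I(A:B)_\Psi+\varepsilon .$$

*Proof.* Suppose not. Then there are counterexamples $\Psi^n$, on varying spaces $A',B'$, for which both conditional mutual informations tend to zero. Pass to a subsequence with $\Psi^n_{AB}\to\sigma$. By continuity,
$$E_F(\sigma)\ge\tfrac12I(A:B)_\sigma+\varepsilon. \tag{3}$$

**The first Markov condition.** By the recovery theorem, there are channels $\mathcal R_n:B\to BB'$ with $\|\mathcal R_n(\sigma)-\Psi^n_{ABB'}\|_1\to0$. The channels $\operatorname{tr}_{B'}\circ\mathcal R_n$ act on the fixed space $B$. Along a subsequence they converge to a channel $\mathcal T$ with $\mathcal T(\sigma)=\sigma$.

Let $\mathcal V:B\to BC$ be a Stinespring isometry of $\mathcal T$. Its Choi state purifies that of $\mathcal T$. Uhlmann's theorem gives channels $\mathcal N_n:C\to B'$ for which the Choi states of $\mathcal N_n\circ\mathcal V$ and $\mathcal R_n$ are at distance $o(1)$. The input dimension is fixed, so their diamond distance is also $o(1)$.

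The state $\mathcal V(\sigma)$ has $AB$-marginal $\sigma$, and $\mathcal V$ is an isometry. Thus $I(A:BC)=I(A:B)$ in this state, that is, $I(A:C|B)=0$. The Markov structure theorem gives a decomposition $B=\bigoplus_jL_j\otimes R_j$, independent of $n$, with
$$\mathcal V(\sigma)=\bigoplus_jq_j\,\sigma_j^{AL_j}\otimes\xi_j^{R_jC}.$$
Consequently $\Psi^n_{ABB'}$ is at distance $o(1)$ from $\bigoplus_jq_j\,\sigma_j\otimes\mathcal N_n(\xi_j)$.

**The second Markov condition.** Let $s_j$ be a purification of $\sigma_j$ on $AL_jG$, for a fixed space $G$, and let $K$ be a register holding $j$. Since $\Psi^n$ is pure, Uhlmann's theorem gives channels $A'\to KG$ that map $\Psi^n$ to within $o(1)$ of
$$\sum_jq_j\,|j\rangle\langle j|_K\otimes s_j\otimes\mathcal N_n(\xi_j).$$
After tracing out $B'$, the outputs converge, on a fixed space, to
$$\theta=\sum_jq_j\,|j\rangle\langle j|_K\otimes s_j\otimes\xi_j^{R_j},\qquad\theta_{AB}=\sigma .$$
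Since $I(A':B|A)\to0$, data processing and continuity give $I(KG:B|A)_\theta=0$. Using the chain rule and the purity of $s_j$,
$$0=I(G:B|AK)_\theta=\sum_jq_j\big[2S(L_j)-I(A:L_j)\big]_{\sigma_j}.$$
By convexity of $E_F$ and the bound $E_F(\sigma_j)\le S(L_j)_{\sigma_j}$,
$$E_F(\sigma)\le\sum_jq_jS(L_j)_{\sigma_j}=\tfrac12I(A:B|K)_\theta\le\tfrac12I(A:BK)_\theta=\tfrac12I(A:B)_\sigma .$$
The last equality holds because $j$ can be read from $B$ without disturbing $\sigma$. This contradicts (3). ∎

*Proof of Theorem 4.* Given $\varepsilon>0$, take $\delta\le1$ from Lemma 7. Apply Lemma 6 with $\varepsilon\delta$ in place of $\varepsilon$. By Markov's inequality, the members of the resulting ensemble satisfy the hypotheses of Lemma 7 except with probability at most $2\varepsilon$. Convexity gives
$$E_F(\rho)\le\tfrac12I(A:B|W)+\varepsilon+2\varepsilon\log d\le e+2\varepsilon(1+\log d).$$
Let $\varepsilon\to0$. ∎

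## 5. Proof of Theorem 1

Call an ensemble $\rho=\sum_zp_z\psi_z$ *tight* if
$$E_D^{\rm PPT}(\rho)\ge\sum_zp_zE(\psi_z).$$
Tensor powers of a tight ensemble are tight. Under the hypothesis of Theorem 1, Lemma 5 and Theorem 4 give $E_D^{\rm PPT}=E_C=E_F$. Thus every optimal ensemble is tight.

Fix two members of a tight ensemble, with arbitrary Schmidt decompositions
$$\psi=\sum_k\sqrt{\lambda_k}\,v_k\otimes\bar w_k,\qquad\psi'=\sum_l\sqrt{\lambda'_l}\,v'_l\otimes\bar w'_l .$$
All coefficients are positive, and the bar denotes conjugation in the basis that defines $\Gamma$. Put
$$a_{kl}=\langle v_k|v'_l\rangle,\qquad b_{kl}=\langle w_k|w'_l\rangle,\qquad c=\langle\psi|\psi'\rangle .$$
The pair is locally orthogonal exactly when $a=0$ or $b=0$. We obtain constraints on $a$ and $b$ from two different choices in Rains' bound.

**Lemma 8.**

(i) If $\lambda_k=\lambda_{k'}$ and $\lambda'_l=\lambda'_{l'}$, then $a_{kl}b_{k'l'}=b_{kl}a_{k'l'}$.

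(ii) For all indices, $|a_{kl}||b_{k'l'}|=|b_{kl}||a_{k'l'}|$.

*Proof.* (i) For each distinct Schmidt coefficient $\lambda$ of $\psi$, let $m_\lambda$ be its multiplicity. Let $\Phi_\lambda$ be the projector onto the line spanned by $\sum_{k:\lambda_k=\lambda}v_k\otimes\bar w_k$. Define $\tau_\psi=\sum_\lambda\lambda\Phi_\lambda$. Then
$$D(\psi\|\tau_\psi)=E(\psi),\qquad\tau_\psi^\Gamma=\sum_\lambda\frac\lambda{m_\lambda}F_\lambda,$$
where
$$F_\lambda=\sum_{k,k':\ \lambda_k=\lambda_{k'}=\lambda}|v_k\otimes w_{k'}\rangle\langle v_{k'}\otimes w_k|$$
is the swap on a subspace of dimension $m_\lambda^2$. In particular, $\|\tau_\psi^\Gamma\|_1=\sum_\lambda\lambda m_\lambda=1$.

Put $\tau=\sum_zp_z\tau_{\psi_z}$. Joint convexity gives $D(\rho\|\tau)\le\sum_zp_zE(\psi_z)$, and the triangle inequality gives $\|\tau^\Gamma\|_1\le1$. Tightness and Rains' bound therefore force $\|\tau^\Gamma\|_1=1$.

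Let $H=\operatorname{sign}(\tau^\Gamma)$, a Hermitian contraction. Since $\operatorname{tr}H\tau^\Gamma=1$, we have $\operatorname{tr}HF_\lambda=\|F_\lambda\|_1$ for every block of every member. Hence $H$ agrees with each $F_\lambda$ on the range of $F_\lambda$.

Now evaluate $\langle v_{k'}\otimes w_k|H|v'_l\otimes w'_{l'}\rangle$. Letting $H$ act to the left gives $a_{kl}b_{k'l'}$. Letting it act to the right gives $a_{k'l'}b_{kl}$.

(ii) Apply (i) to the following two members of the fourth tensor power of the ensemble:
$$\psi\otimes\psi'\otimes\psi\otimes\psi',\qquad\psi'\otimes\psi\otimes\psi\otimes\psi' .$$
Their overlap matrices are $a\otimes a^\dagger\otimes1\otimes1$ and $b\otimes b^\dagger\otimes1\otimes1$. The row indices $(k,l,k',l')$ and $(k',l',k,l)$ have equal Schmidt coefficients. So do the column indices $(l,k,k',l')$ and $(l',k',k,l)$. Part (i) gives $|a_{kl}|^2|b_{k'l'}|^2=|b_{kl}|^2|a_{k'l'}|^2$. ∎

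**Lemma 9.** For every $k$ and every $\mu>0$,
$$\sum_{l:\ \lambda'_l=\mu}a_{kl}\overline{b_{kl}}=\begin{cases}c&\text{if }\lambda_k=\mu,\\0&\text{otherwise.}\end{cases}$$

*Proof.* Put $e_k=v_k\otimes\bar w_k$ and $\sigma_\psi=\sum_k\lambda_k|e_k\rangle\langle e_k|$. Make the same construction for every member. Then $D(\psi\|\sigma_\psi)=E(\psi)$, and $\sigma=\sum_zp_z\sigma_{\psi_z}$ is separable. Tightness and Rains' bound force equality in joint convexity:
$$D(\rho\|\sigma)=\sum_zp_zD(\psi_z\|\sigma_{\psi_z}). \tag{4}$$

We analyze this equality by the variational method of [22]. For states $\omega,\nu$ and $t>0$, let
$$q_t(\omega,\nu)=\min_X\Big\{\operatorname{tr}\big[(1-X)^\dagger\omega(1-X)\big]+t\operatorname{tr}\big[X\nu X^\dagger\big]\Big\}.$$
In eigenbases $\{|i\rangle\}$ of $\omega$ and $\{|j\rangle\}$ of $\nu$, minimization entry by entry gives
$$q_t(\omega,\nu)=\sum_{i,j}|\langle i|j\rangle|^2\frac{t\,\omega_i\nu_j}{\omega_i+t\nu_j},$$
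with $0/0=0$. If $\operatorname{supp}\omega\subseteq\operatorname{supp}\nu$, integration yields
$$D(\omega\|\nu)=\int_0^\infty\Big(\frac1{1+t}-\frac{q_t(\omega,\nu)}t\Big)dt .$$

As a minimum of linear functions, $q_t$ satisfies $q_t(\rho,\sigma)\ge\sum_zp_zq_t(\psi_z,\sigma_{\psi_z})$. By (4) and continuity in $t$, equality holds for every $t>0$. So a minimizer $X$ for $(\rho,\sigma)$ is a minimizer for every member simultaneously.

The stationarity equation for $\psi$ is $tX\sigma_\psi=|\psi\rangle\langle\psi|(1-X)$. It implies
$$\langle\psi|X=\langle\psi|(1+t\sigma_\psi)^{-1},\qquad Xe_k=\frac{\sqrt{\lambda_k}}{1+t\lambda_k}\,\psi .$$
The first identity also holds with $\psi'$ in place of $\psi$. Compute $\langle\psi'|X|e_k\rangle$ in both ways and take complex conjugates:
$$\sum_l\frac{\sqrt{\lambda'_l}}{1+t\lambda'_l}\,a_{kl}\overline{b_{kl}}=\frac{c\sqrt{\lambda_k}}{1+t\lambda_k}\qquad\text{for all }t>0 .$$
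The functions $t\mapsto(1+t\mu)^{-1}$ are linearly independent for distinct $\mu$, which proves the lemma. ∎

*Proof of Theorem 1.* Suppose $a\ne0$ and $b\ne0$. By Lemma 8(ii), there is $\kappa>0$ with $|b_{kl}|=\kappa|a_{kl}|$ for all $k,l$.

Let $a^{\lambda\mu}$ and $b^{\lambda\mu}$ be the blocks with $\lambda_k=\lambda$ and $\lambda'_l=\mu$. By Lemma 8(i), $b^{\lambda\mu}=\gamma_{\lambda\mu}a^{\lambda\mu}$ with $|\gamma_{\lambda\mu}|=\kappa$. The left side in Lemma 9 therefore equals
$$\overline{\gamma_{\lambda_k\mu}}\sum_{l:\ \lambda'_l=\mu}|a_{kl}|^2 .$$
We conclude that:

- $a^{\lambda\mu}=0$ whenever $\lambda\ne\mu$;
- $c\ne0$, because $a\ne0$;
- every row of $a$ has squared norm $|c|/\kappa$;
- $b=\gamma a$ for the single constant $\gamma=\kappa\bar c/|c|$.

These conclusions hold for all choices of Schmidt bases. Applying the same unitary to the $v_k$ and the $w_k$ within a block leaves $\psi$ unchanged. So we may take the block-diagonal matrix $aa^\dagger$ to be diagonal. It is then a positive multiple of the identity. By symmetry, so is $a^\dagger a$.

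Thus $a$ is a multiple of a unitary that matches equal Schmidt coefficients. Absorb this unitary into the bases of $\psi'$. Then $\lambda_k=\lambda'_k$ and
$$\langle v_k|v'_l\rangle=\alpha\delta_{kl},\qquad\langle\bar w_k|\bar w'_l\rangle=\beta\delta_{kl}$$
for scalars $\alpha,\beta$. Choose unit vectors with $\langle x|x'\rangle=\alpha$. The assignments $|k\rangle\otimes x\mapsto v_k$ and $|k\rangle\otimes x'\mapsto v'_k$ preserve inner products, so they extend to an isometry. Do the same on Bob's side. The pair is then parallel, with $\varphi=\sum_k\sqrt{\lambda_k}|kk\rangle$. ∎

## 6. Proofs of Theorems 2 and 3

**Theorem 2(a).** It suffices to prove $J(\rho)<E_C(\rho)$. Suppose not. Then Theorem 4 gives $J(\rho)=E_F(\rho)$.

An optimal ensemble has an entangled member $\psi$, of weight $p$ and with local support projectors $P,Q$. Since $P\otimes Q$ has rank at least four, its range meets $\operatorname{supp}\rho$ in dimension at least two. Choose a unit vector $\chi\perp\psi$ in this intersection. Define $\omega_t$ and $\xi_t$ by
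$$\omega_t=(1-t)|\psi\rangle\langle\psi|+t|\chi\rangle\langle\chi|,\qquad\rho=\tfrac p2\,\omega_t+\big(1-\tfrac p2\big)\xi_t .$$

The state $\xi_0$ has the same support as $\rho$, so $\xi_t$ is a state for $t$ in some interval $[0,t_0]$ with $t_0>0$. Convexity on this interval gives $E_F(\xi_t)\le E_F(\xi_0)+O(t)$. Optimality of the ensemble gives
$$\tfrac p2E(\psi)+\big(1-\tfrac p2\big)E_F(\xi_0)\le E_F(\rho).$$

The marginals of $\omega_t$ stay inside the supports of those of $\psi$, so their entropies are $E(\psi)+O(t)$. In contrast, $S(\omega_t)\ge t\log(1/t)$. Decompose $\rho$ into $\omega_t$ and an optimal ensemble for $\xi_t$. This gives
$$J(\rho)\le E_F(\rho)-\tfrac p4\,t\log(1/t)+O(t),$$
a contradiction for small $t$. ∎

**Theorem 2(b).** Let $\rho$ be entangled, with support $S$ of dimension $r$, and suppose $E_D^{\rm PPT}(\rho)=E_C(\rho)$. Take a member $\psi$ of an optimal ensemble with Schmidt rank $k\ge2$ and local support projectors $P,Q$.

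By Theorem 1, $P\otimes Q$ maps every member to a multiple of $\psi$. The members span $S$, so
$$S=\mathbb C\psi\oplus S',\qquad S'\subseteq\ker(P\otimes Q).$$
For fixed $k$, the pairs $(\mathbb C\psi,S')$ of this kind, if there are any, form a smooth manifold of real dimension
$$2\big[k(d_A+d_B-k)-1+(r-1)(d-k^2-r+1)\big].$$
The Grassmannian of $r$-dimensional subspaces has real dimension $2r(d-r)$. This is larger by
$$2\big[(d_A-k)(d_B-k)+(r-1)(k^2-2)\big]>0 .$$
So the possible supports lie in a finite union of null sets. ∎

**Theorem 3(a).** Suppose $E_D^{\rm PPT}=E_C$, and take an optimal ensemble. Since $d_A\le3$, Alice's supports for any two entangled members intersect nontrivially. By Theorem 1, such a pair is either orthogonal on Bob's side, or parallel with $|\langle x|x'\rangle|=1$.

Join two entangled members if they are not orthogonal on Bob's side. Within a connected component $c$, all members have the same marginal on $A$. Write them as $\sum_k\sqrt{\lambda_k}\,v_k\otimes u^z_k$ with common vectors $v_k$. Both alternatives above give
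$$\langle u_k^z|u_l^{z'}\rangle=g_{zz'}\delta_{kl}$$
for a Gram matrix $g$. Hence the span of the $u_k^z$ factors as $B_c\otimes B'_c$, with $u_k^z=|k\rangle\otimes y_z$. The component contributes a term $p_c\varphi_c\otimes\sigma_c$. Different components are orthogonal on Bob's side.

A product member $x\otimes y$ cannot be parallel to an entangled one, so it is locally orthogonal to every member of $c$. This means that $P_cx=0$ or $Q_cy=0$. The product members make up $p_0\sigma_0$.

Conversely, suppose $\rho$ has the stated form. Bob measures the projectors $Q_c$ and announces the result, and Alice then tests $P_c$. They obtain $\varphi_c$ with probability $p_c$. Thus $E_D\ge\sum_{c\ge1}p_cE(\varphi_c)\ge E_F\ge E_C$. ∎

**Theorem 3(b).** Suppose $E_D^{\rm PPT}=E_C$, and fix a member $\psi$ of an optimal ensemble. If all members different from $\psi$ are locally orthogonal to it, they coincide, because the rank is two. This gives the first form.

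Otherwise some member $\psi'\ne\psi$ is parallel to $\psi$. The support is then $\varphi\otimes\operatorname{span}\{x\otimes y,x'\otimes y'\}$, so every member has the form $\varphi\otimes\chi$. If $\chi$ were entangled, this member would have larger Schmidt rank than $\psi$, and its local supports would contain those of $\psi$. It would be neither parallel nor locally orthogonal to $\psi$. So every $\chi$ is a product vector, which gives the second form.

Both forms are reversible: use a local measurement in the first case and discard $\sigma$ in the second. ∎

## 7. How far the converse of Theorem 1 holds

Neither alternative in Theorem 1 can be dropped. Parallel pairs occur in the reversible states $\varphi\otimes\sigma$ with $\sigma$ separable. Moreover, every mixture of pairwise locally orthogonal pure states has $E_D^{\rm PPT}=E_C$. Indeed, the projectors $P_z\otimes Q_z$ and their complement form a PPT instrument that identifies each member without disturbing it.

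From dimension $4\times4$ on, however, the pairwise condition is not sufficient, because unentangled labels can be locally unreadable. Let $\sigma_0$ be the equal mixture of $|0{+}\rangle$ and $|{+}0\rangle$, and let $\sigma_1$ be the equal mixture of $|11\rangle$ and $|{-}{-}\rangle$. These are orthogonal separable states of the kind used for data hiding in [23]. With the Bell states $\Phi_\pm=(|00\rangle\pm|11\rangle)/\sqrt2$, put
$$\rho=\tfrac12(\sigma_0\otimes\Phi_++\sigma_1\otimes\Phi_-).$$
Its evident four-member ensemble satisfies the pairwise condition.

Let $V$ be the unitary equal to $(-1)^j$ on $\operatorname{supp}\sigma_j$. Every unit vector in $\operatorname{supp}\rho$ has the form $(\chi\otimes|00\rangle+V\chi\otimes|11\rangle)/\sqrt2$, and so has entanglement at least $\log2$. Hence the ensemble is optimal and $E_F(\rho)=\log2$.

We claim that $V^\Gamma$ is not unitary. It has the same expectations $\pm1$ as $V$ on the four real product vectors above. These span the space, so unitarity would force $V^\Gamma=V$. But for the Pauli matrix $Y$ we have $\operatorname{tr}V(Y\otimes Y)=-4/3$, and $\Gamma$ reverses the sign of $Y\otimes Y$. This proves the claim.

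Since $\|V^\Gamma\|_2=2$, it follows that $\|V^\Gamma\|_1<4$. The maximally mixed state $\rho'$ on $\operatorname{supp}\rho$ therefore has
$$\|\rho'^\Gamma\|_1=1+\tfrac14\|V^\Gamma\|_1<2,$$
while $\|\rho^\Gamma\|_1\le2$. For $\tau=(1-t)\rho+t\rho'$ we have $D(\rho\|\tau)=O(t^2)$. Rains' bound with small $t$ gives $E_D^{\rm PPT}(\rho)<\log 2=E_F(\rho)$. By Theorem 1, $\rho$ is irreversible.

What remains open in higher dimensions is to decide, among the labelled mixtures allowed by Theorem 1, which labels can be read by LOCC with asymptotically no loss of entanglement.

## References

1. O. Rudolph, *A new class of entanglement measures*, arXiv:math-ph/0005011.
2. M. Donald, M. Horodecki, O. Rudolph, J. Math. Phys. 43, 4252 (2002); M., P. and R. Horodecki, Phys. Rev. Lett. 84, 2014 (2000).
3. C. Bennett, H. Bernstein, S. Popescu, B. Schumacher, Phys. Rev. A 53, 2046 (1996).
4. P., R. and M. Horodecki, Acta Phys. Slovaca 48, 141 (1998).
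5. K. Vollbrecht, R. Werner, M. Wolf, *On the irreversibility of entanglement distillation*, arXiv:quant-ph/0301072.
6. G. Vidal, J. I. Cirac, arXiv:quant-ph/0102036 and quant-ph/0107051; G. Vidal, W. Dür, J. I. Cirac, arXiv:quant-ph/0112131.
7. M. Cornelio, M. de Oliveira, F. Fanchini, arXiv:1007.0228; A. Winter, D. Yang, Phys. Rev. Lett. 116, 120404 (2016).
8. X. Wang, R. Duan, Phys. Rev. Lett. 119, 180506 (2017); L. Lami, B. Regula, Nature Phys. 19, 184 (2023); T. V. Kondra et al., arXiv:2607.27195.
9. D. Yang, M. Horodecki, R. Horodecki, B. Synak-Radtke, arXiv:quant-ph/0506138.
10. P. Hayden, D. Leung, A. Winter, arXiv:quant-ph/0407049.
11. D.-D. Dong, X.-K. Song, L. Ye, G. Adesso, D. Wang, arXiv:2611.40180.
12. L. Lami, *On PPT entanglement distillation*, arXiv:2610.12454.
13. P. Hayden, M. Horodecki, B. Terhal, J. Phys. A 34, 6891 (2001).
14. P. Shor, Commun. Math. Phys. 246, 453 (2004); M. Hastings, Nature Phys. 5, 255 (2009).
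15. D. Yang et al., IEEE Trans. Inf. Theory 55, 3375 (2009).
16. M. Christandl, A. Winter, J. Math. Phys. 45, 829 (2004).
17. E. Rains, IEEE Trans. Inf. Theory 47, 2921 (2001).
18. O. Fawzi, R. Renner, Commun. Math. Phys. 340, 575 (2015).
19. P. Hayden, R. Jozsa, D. Petz, A. Winter, Commun. Math. Phys. 246, 359 (2004).
20. M. Nielsen, Phys. Rev. A 61, 064301 (2000); R. Alicki, M. Fannes, J. Phys. A 37, L55 (2004).
21. P. Raghavendra, N. Tan, Proc. SODA 2012; F. Brandão, A. Harrow, Commun. Math. Phys. 353, 469 (2017).
22. H. Kosaki, J. Operator Theory 16, 335 (1986); A. Jenčová, M. B. Ruskai, Rev. Math. Phys. 22, 1099 (2010).
23. F. A. Mele, L. Lami, *Optimising quantum data hiding*, preprint (2025).
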